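# The scaling limit of the spine of critical random 2-SAT

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider random 2-SAT in its critical window, allowing variable weights with a finite third moment. Bollobás, Borgs, Chayes, Kim and Wilson introduced the spine as the order parameter of the 2-SAT transition, and showed that in the uniform model its mean size in the window is of order $n^{2/3}$. We prove that the rescaled size of the spine converges in distribution to a universal limit. The convergence is joint across the window, and joint with the weight of the spine, the backbone, the number of contradictory variables and the MAX 2-SAT optimum. We give formulas for all moments of the limit and show that it becomes inverse Gaussian at the bottom of the window.

## 1. Introduction and main results

Let $x_1,\dots,x_n$ be Boolean variables with positive weights $w_1,\dots,w_n$, which may depend on $n$. Both literals $x_i,\bar x_i$ have weight $w_i$, and $w(L)$ is the total weight of a set $L$ of literals. Attach an independent standard exponential variable to each clause $\ell\vee\ell'$ on two distinct variables. For $\lambda\in\mathbb R$, let $F_n(\lambda)$ be the conjunction of the clauses whose exponential is at most
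$$(1+\lambda n^{-1/3})\,\frac{w_\ell w_{\ell'}}{2\sum_i w_i}.$$
When $w\equiv1$ this is the usual random 2-SAT formula, with about $n+\lambda n^{2/3}$ clauses. The transition at clause density $1$ was found in [7, 14], and [6] showed that $\lambda$ parametrises its critical window.

A clause $\ell\vee\ell'$ gives two arcs $\bar\ell\to\ell'$ and $\bar\ell'\to\ell$. We write $\rightsquigarrow$ for reachability along arcs. We study four statistics of a formula $F$.

- The *spine* is $S(F)=\{\ell:\ell\rightsquigarrow\bar\ell\}$.
- $D(F)$ is the least number of clauses violated by an assignment.
- The *backbone* $B(F)$ is the set of literals that are false in every assignment violating only $D(F)$ clauses.
- $Y(F)$ is the number of *contradictory* variables, those with both literals in $S(F)$.

### 1.1. Our contributions

The spine plays the part in 2-SAT that the largest component plays in the random graph. For the random graph, Aldous [3] found the limit law of the order parameter in the window. For the spine, [6, Theorem 1.4] gives $\mathbb E|S|=\Theta(n^{2/3})$ there. Two questions remain, and we answer both positively.

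1. Does $n^{-2/3}|S|$ converge in distribution, and is the limit universal?
2. Does the contradictory part of the formula have a scaling limit with cubic kernels, as the complex part of the random graph does?

We assume that for some $\mu,\mu'\in(0,\infty)$,
$$\max_i w_i=o(n^{1/3}),\qquad \frac1n\sum_i w_i^r=\mu+o(n^{-1/3})\ \ (r=1,2),\qquad \frac1n\sum_i w_i^3\to\mu'. \tag{1.1}$$
Put $\gamma=(2\mu^3/\mu'^2)^{1/3}$ and $\sigma=(2\mu\gamma)^{1/2}$. In the uniform model $\gamma=2^{1/3}$ and $\sigma=2^{2/3}$.

**Theorem 1.1.** *There is a process $(\Sigma,\Xi,\Delta,\Upsilon)$ indexed by $\mathbb R$ such that, for all weights satisfying (1.1), the statistics of $F_n(\lambda)$ satisfy*
$$\Big(\frac{|S|}{n^{2/3}},\frac{w(S)}{n^{2/3}},\frac{|B|}{n^{2/3}},\frac{w(B)}{n^{2/3}},D,\frac{Y}{n^{1/3}}\Big)\longrightarrow\big(\sigma\Sigma,\sigma\Sigma,\sigma\Xi,\sigma\Xi,\Delta,\gamma\Upsilon\big)(\gamma\lambda)$$
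*in the sense of finite-dimensional distributions in $\lambda$. All moments converge, and $\limsup_n\mathbb E\exp(\theta n^{-2/3}|S|)<\infty$ for every $\theta$.*

Let $\mathcal A$ be the area under a standard Brownian excursion.

**Theorem 1.2.** *The limit of the spine has the following properties.*

*(a) For every $\Lambda\in\mathbb R$,*
$$\mathbb E\Sigma(\Lambda)=\int_0^\infty\mathbb E\big[e^{2t^{3/2}\mathcal A}-e^{t^{3/2}\mathcal A}\big]\,e^{-\Lambda^2t/2+\Lambda t^2-2t^3/3}\,\frac{dt}{\sqrt{2\pi t^3}}.$$

*(b) As $\Lambda\to-\infty$, $\Lambda^2\Sigma(\Lambda)$ converges in distribution to the time at which a Brownian motion with drift $1$ first reaches $1/2$.*

*(c) For every $\Lambda$, the variable $\Sigma(\Lambda)$ is almost surely positive and has unbounded support.*

All moments of $\Sigma(\Lambda)$ are given in (2.7). The answer to the second question is a corollary of the proof.

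**Corollary 1.3.** *With high probability, the subformula of $F_n(\lambda)$ induced by its contradictory variables is empty or is a subdivision of a formula in which each variable occurs three times. That formula and the lengths of the subdivided clauses, divided by $n^{1/3}$, converge jointly in distribution.*

Informally, the limit is described by marking about $n^{1/3}$ random literals. Whether a mark lies in the spine is decided by a bounded number of implication chains, each of length of order $n^{1/3}$. The way these chains meet, together with their lengths, has a limiting density expressed through Brownian motion with parabolic drift. The probability that no mark is in the spine is then the Laplace transform of $\Sigma$. Section 2 gives the precise definition.

### 1.2. Relation to prior work

The backbone was introduced by Monasson and Zecchina [20], and the spine in [6]. The latter paper shows that $n^{-2/3}\mathbb E|S|$ is asymptotic to $1/(2\lambda^2)$ below the window and to $4\lambda$ above it, and it bounds the variance. Coppersmith, Gamarnik, Hajiaghayi and Sorkin [8] showed that $\mathbb ED$ is of order $1$ in the window.

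The closest earlier work is by Dovgal [10]. As $\lambda\to-\infty$, he proves that contradictory components have cubic kernels, finds the law of $Y$, and describes the tree-like structure of the spine. To our knowledge, limit laws for the spine, the backbone and the contradictory part were not known inside the window, even for $w\equiv1$.

Dovgal, de Panafieu and Ravelomanana [11] enumerate formulas exactly according to their strong components, and predict the probability of satisfiability numerically. Our identity (2.1) is a relative of their decomposition. We need the convergence of that probability as a normalisation, so we prove it along the way, but we do not evaluate its limit.

The scale $n^{1/3}$ for the number of variables that can be fixed at criticality appears in work of Basse-O'Connor and Skjøtt [5]. Critical unit propagation was studied non-rigorously in [9]. Thresholds for weighted 2-SAT are found in [13], and the scaling limit of the critical random digraph in [15].

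Our starting point is an idea of Addario-Berry, Bell, Deka, Donderwinkel, Maniyar, Wang and Winter [1], developed for rank-1 random graphs. They run the exploration of [3, 19] from one family of exponential clocks and leave the *root selector* free. The roots then affect the walk only through their total weight, which fixes the level it must reach. Comparing uniform with weight-biased roots gives access to both sizes and weights.

We apply this idea to unit propagation, with unit clauses as roots. Uniform roots measure $|S|$ and weight-biased roots measure $w(S)$, in the manner of a ghost field [2]. A contradictory subformula also acts on the remaining variables as a weight-biased selector, so one walk handles all three.

There is an obstacle: two roots outside the spine can contradict each other, and this happens with probability of order $1$. Satisfiability after adding the roots therefore does not reveal the spine. We instead determine the limit law of the entire lean kernel, in the sense of Kullmann [18], of the formula with its roots. We count these kernels by suppressing variables of degree two, as is done for graphs in [17].

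We expect Theorem 1.1 to hold in a Skorokhod topology as well, but we do not prove this.

### 1.3. Root selectors and the exploration process

From now on, a *formula* on a finite variable set $V$ consists of a multiset of 2-clauses and a multiset of unit clauses, called *marks*. The clauses $\ell\vee\ell$ and $\ell\vee\bar\ell$ are allowed. Satisfiability refers to all clauses, while arcs and the statistics $S,B,D,Y$ refer only to the 2-clauses.

Let $a\in(0,\infty)^V$ and $h\in[0,\infty)^V$, and give each literal the values of its variable. In the random formula $F(a,h)$ the multiplicities are independent Poisson variables. Their means are $a_\ell a_{\ell'}$ for $\ell\vee\ell'$ with $\ell\ne\ell'$, $a_\ell^2/2$ for $\ell\vee\ell$, and $h_\ell$ for the mark $\ell$. Let $\pi(a,h)$ be the probability that $F(a,h)$ is satisfiable, and put $\pi(a)=\pi(a,0)$. Define
$$\eta=\Big(2\sum_ia_i^3\Big)^{1/3},\qquad a_*=\max_ia_i,\qquad \operatorname{dist}(a,\Lambda)=\eta+\frac{a_*}\eta+\Big|\frac{2\sum_ia_i^2-1}{\eta^2}-\Lambda\Big|.$$
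A sequence of vectors $a$ is *$\Lambda$-critical* if $\operatorname{dist}(a,\Lambda)\to0$. An accompanying sequence $h$ is a *root selector of intensity* $\theta\in[0,\infty)$ if
$$\frac2\eta\sum_ih_ia_i\to\theta\qquad\text{and}\qquad\sum_ih_i^2\to0 .$$
The main example, for constants $\alpha,\alpha'\ge0$, is
$$a_i=w_i\Big(\frac{1+\lambda n^{-1/3}}{2\sum_jw_j}\Big)^{1/2},\qquad h_i=n^{-2/3}(\alpha+\alpha'w_i). \tag{1.2}$$
By (1.1), here $\eta^2\sim\gamma^{-1}n^{-1/3}$, the sequence $a$ is $\gamma\lambda$-critical, and $h$ has intensity $\sigma(\alpha+\alpha')$.

We now explore $F(a,0)$ from a set $\mathcal R$ of root literals. Assume that $\mathcal R$ is *consistent*, meaning that it contains no complementary pair. Represent each literal $\ell$ by an interval of length $a_\ell$. The 2-clauses are then the points of a unit-rate Poisson process on unordered pairs of points of these intervals.

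Set the roots true and put the intervals of their negations in a queue. Scan the queue at unit speed, revealing the pairs that join the current point to an unscanned point. There are three cases.

- If the other point belongs to a true literal, do nothing.
- If it belongs to a literal $\ell$ of an unassigned variable, set $\ell$ true and append the interval of $\bar\ell$ to the queue.
- If it lies in the queue, record a *conflict* and continue.

An unassigned variable $i$ is reached at rate $2a_i$. With independent clocks $J_i\sim\operatorname{Exp}(2a_i)$, the unscanned length of the queue is therefore
$$Q(t)=a(\mathcal R)-t+\sum_{i\notin\operatorname{var}\mathcal R}a_i\mathbf 1_{\{J_i\le t\}},$$
up to its first zero $\tau$. Given the clocks, conflicts arrive as a Poisson process of rate $Q(t)$.

Every value we set is forced by the roots. If there is no conflict, every clause meeting an assigned variable is satisfied. The clauses within $I=\{i\notin\operatorname{var}\mathcal R:J_i>\tau\}$ are still unrevealed. Hence
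$$\mathbb P\big(F(a,0)\wedge\mathcal R\text{ is satisfiable}\big)=\mathbb E\Big[e^{-\int_0^\tau Q}\,\pi(a|_I)\Big]. \tag{1.3}$$

### 1.4. Notation

Limits are taken as $n\to\infty$ unless stated otherwise. The positive constants $c,C$ may change from line to line and may depend on the sequences $a,h$. Bounds involving them are claimed for all large $n$. For a set $L$ of literals, $\operatorname{var}L$ is its set of variables, $a(L)=\sum_{\ell\in L}a_\ell$, and $h(L)=\sum_{\ell\in L}h_\ell$.

## 2. Proofs of the main theorems

This section proves the results of Section 1.1 from estimates established later. We begin by defining the limit.

**Cores.** An *autarky* is a consistent set $L$ of literals such that every clause or mark containing a variable of $L$ contains a literal of $L$. A formula is *lean* if its only autarky is empty. In a lean formula every literal occurs at least once.

Let $U$ be the set of variables of $F$ that lie in no autarky. The *core* of $F$, also called its lean kernel, is the induced formula $F[U]$. If $L,L'$ are autarkies, so is $L\cup\{\ell\in L':\operatorname{var}\ell\notin\operatorname{var}L\}$. Thus a single autarky covers $V\setminus U$. Any autarky of $F[U]$ would extend it, so the core is lean.

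Conversely, suppose that $F[U']$ is lean and some autarky has variable set $V\setminus U'$. Then $U'=U$, because autarkies restrict to induced subformulas.

In a formula without marks, $\ell$ lies in an autarky exactly when the set reachable from $\ell$ is consistent, that is, when $\ell\notin S(F)$. In that case $U$ is the set of contradictory variables. Imposing an autarky never increases the number of violated clauses, so also $B(F)\subseteq S(F)$.

For a formula $H$, let $d_\ell$ and $k_\ell$ count the occurrences of $\ell$ in 2-clauses and in marks. Let $1/\omega(H)$ be the product of the factorials of all multiplicities, times $2$ for each copy of a clause of the form $\ell\vee\ell$. For $H$ lean on $U$, put $b=2\sum_{i\in U}a_i$. Then
$$\mathbb P\big(F(a,h)\text{ has core }H\big)=\omega(H)\prod_\ell a_\ell^{d_\ell}h_\ell^{k_\ell}\;e^{-b^2/2-2\sum_{i\in U}h_i}\;\pi\big(a|_{V\setminus U},\,h+ba\big). \tag{2.1}$$
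The factors before $\pi$ give the probability that $F[U]=H$. An autarky covering $V\setminus U$ must satisfy each clause between $U$ and $V\setminus U$ through its literal outside $U$. These clauses therefore act as extra marks of rate $ba_\ell$, which gives the last factor.

**Shapes.** A *link* is an unmarked variable each of whose literals occurs exactly once. A cycle of links would give an autarky. So the 2-clauses of a lean formula split uniquely into *chains*
$$\ell\vee z_1,\quad \bar z_1\vee z_2,\quad\dots,\quad\bar z_j\vee\ell'.$$
Here the $z_i$ are literals of links, $\ell$ and $\ell'$ are not, and $j\ge0$ is the *length*. Replacing each chain by $\ell\vee\ell'$ gives the *shape* $K$. The reverse operation is *subdivision*.

Subdivision does not affect leanness. Indeed, an autarky that satisfies $\ell\vee\ell'$ extends along the chain. Conversely, an autarky containing a literal of a link contains $\ell$ or $\ell'$, and it restricts to an autarky of the shape.

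We write $v,m,k$ for the numbers of variables, 2-clauses and marks of $K$. We label its variables by $\{1,\dots,v\}$ uniformly at random. We list its 2-clauses in a fixed order, breaking ties at random, and denote their lengths by $\mathbf j=(j_1,\dots,j_m)$, with sum $j$.

The number $\omega(H)\prod_\ell d_\ell!\,k_\ell!$ counts the pairings of labelled literal occurrences that produce $H$. This has two consequences.

- **(P1)** The sum of $\omega$ over all formulas with given $(d_\ell,k_\ell)$ and $\sum d_\ell=2m$ is $(2m-1)!!/\prod_\ell d_\ell!\,k_\ell!$.
- **(P2)** A sum over subdivisions $H$ of $K$, weighted by $\omega(H)$, equals $\omega(K)$ times the corresponding sum over $m$-tuples of sequences of link literals.

Call $K$ *cubic* if each variable has either three occurrences in 2-clauses and no mark, or one occurrence and one mark. Let $\mathcal K$ be the set of nonempty, labelled, lean cubic formulas, and put $\nu(K)=\omega(K)/(2^vv!)$.

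**The limit.** Let $W(t)=W_0(t)+\Lambda t-t^2$, where $W_0$ is a standard Brownian motion. For $\theta\ge0$ and bounded Borel $f$, define
$$\tau_\theta=\inf\{t:W(t)=-\theta\},\qquad A_\theta=\int_0^{\tau_\theta}(\theta+W(t))\,dt,\qquad T_\theta f(\Lambda)=\mathbb E\big[e^{-A_\theta}f(\Lambda-2\tau_\theta)\big],$$
$$\mathcal Vf(\Lambda)=\sum_{K\in\mathcal K:\,k=0}\nu(K)\int_0^\infty\frac{y^{m-1}}{(m-1)!}\,e^{\Lambda y}\,T_{2y}f(\Lambda)\,dy .$$
We shall see that the equation
$$\Phi+\mathcal V\Phi=1 \tag{2.2}$$
has a unique bounded Borel solution. Put $\Psi_\Lambda(\theta)=T_\theta\Phi(\Lambda)$. Let $\mathbf P_{\Lambda,\theta}$ give mass $\Psi_\Lambda(\theta)$ to the empty shape, and for $K\in\mathcal K$ set
$$\mathbf P_{\Lambda,\theta}(K,d\mathbf y)=\nu(K)\,\theta^k\,e^{\Lambda y}\,\Psi_\Lambda(\theta+2y)\,d\mathbf y,\qquad\mathbf y\in(0,\infty)^m,\quad y=\sum_ey_e. \tag{2.3}$$

### 2.1. Convergence of the core

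The following lemma is proved in the appendix. Since $\sqrt2<3/2$, its first two parts show that the sums above converge.

**Lemma 2.1.** *(a) For $\theta\ge0$ and $y>0$,*
$$\sum_{K\in\mathcal K}\nu(K)\theta^k\frac{y^{m-1}}{(m-1)!}\le\frac d{dy}\exp\big(\sqrt2\,y^{3/2}+\theta\sqrt{2y}\big).$$
*(b) With $\Lambda_+=\max(\Lambda,0)$, we have $e^{\Lambda y}T_{2y}1(\Lambda)\le\exp\big(-\tfrac32y^{3/2}+\tfrac12\Lambda y+\tfrac2{27}\Lambda_+^3\big)$.*

*(c) $\mathcal V1(\Lambda)\to0$ as $\Lambda\to-\infty$. Every bounded Borel $f$ with $0\le f\le\mathcal Vf$ vanishes.*

The exploration leaves behind a formula with random weights, so we take upper and lower limits over all critical sequences at once. Let
$$\Phi^+(\Lambda)=\lim_{\varepsilon\downarrow0}\Phi^+_\varepsilon(\Lambda),\qquad\Phi_\varepsilon^+(\Lambda)=\sup\{\pi(a):\operatorname{dist}(a,\Lambda)<\varepsilon\},$$
and define $\Phi^-$ using infima. The functions $\Phi^\pm_\varepsilon$ are semicontinuous, so $\Phi^\pm$ are Borel. Each value $\Phi^\pm(\Lambda)$ is the limit of $\pi(a)$ along some $\Lambda$-critical sequence.

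In the next four statements, $a$ is $\Lambda$-critical and $h$ is a root selector of intensity $\theta$. We allow $h$ to be a finite sum of selectors $h^r$ of intensities $\theta_r$. Marks produced by $h^r$ are then said to have *colour* $r$.

**Proposition 2.2.** *We have*
$$T_\theta\Phi^-(\Lambda)\le\liminf\pi(a,h)\le\limsup\pi(a,h)\le T_\theta\Phi^+(\Lambda).$$
*The probability that the set of literals reachable from the marks is consistent tends to $T_\theta1(\Lambda)$.*

**Proposition 2.3.** *Fix a shape $K$ with $m\ge1$. Let $P_n(K,\mathbf j)$ be the probability that the core of $F(a,h)$ has shape $K$ and lengths $\mathbf j$. Uniformly for $\eta^2j$ bounded, $P_n(K,\mathbf j)=O(\eta^{2m})$, and it is $o(\eta^{2m})$ unless $K$ is cubic.*

*If $K$ is cubic and coloured, with $k_r$ marks of colour $r$, and $\eta^2j\to y$, then every limit point of $\eta^{-2m}P_n(K,\mathbf j)$ lies between the two numbers*
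$$\nu(K)\prod_r\theta_r^{k_r}\;e^{\Lambda y}\,T_{\theta+2y}\Phi^\pm(\Lambda).$$

**Proposition 2.4.** *There is $\varepsilon>0$ such that the core of $F(a,h)$ satisfies*
$$\mathbb E\big[(1+\varepsilon)^m\,2^k\,(1+\eta^2)^j\,;\ m\ge1\big]\le C .$$

The first two propositions are proved in Section 3 and the third in Section 4.

**Theorem 2.5.** *Equation (2.2) has a unique bounded Borel solution, and $\mathbf P_{\Lambda,\theta}$ is a probability measure. The pair $(K,\eta^2\mathbf j)$ describing the core of $F(a,h)$ converges in distribution to $\mathbf P_{\Lambda,\theta}$. In the limit, the marks are coloured independently with probabilities $\theta_r/\theta$.*

*Proof.* A nonempty core with $m=0$ has a variable with both literals marked. This has probability at most $\sum h_i^2\to0$. By Proposition 2.4, the variables $m$, $k$ and $\eta^2j$ are therefore tight. Only finitely many shapes have given $m$ and $k$.

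First take $h=0$. A formula is satisfiable exactly when its core is empty. Sum Proposition 2.3 over shapes and lengths. Tightness, and Fatou's lemma in both directions on bounded sets of lengths, give
$$\mathcal V\Phi^-(\Lambda)\le\liminf\,(1-\pi(a))\le\limsup\,(1-\pi(a))\le\mathcal V\Phi^+(\Lambda).$$
Applying this to sequences attaining $\Phi^\pm(\Lambda)$ yields
$$\Phi^++\mathcal V\Phi^-\le1\le\Phi^-+\mathcal V\Phi^+ .$$
Hence $f=\Phi^+-\Phi^-$ satisfies $0\le f\le\mathcal Vf$, and $f=0$ by Lemma 2.1(c). The common value $\Phi$ solves (2.2). Uniqueness follows by applying Lemma 2.1(c) to the absolute difference of two solutions.

For general $h$, the upper and lower bounds in Propositions 2.2 and 2.3 now agree. They give the atom and the density of $\mathbf P_{\Lambda,\theta}$, and tightness shows that no mass is lost. ∎

### 2.2. From the core to the spine

The shape of the core decides which marks are in the spine, both for the formula and for all of its subformulas.

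**Lemma 2.6.** *Let the core of $F$ have shape $K$. Let $F'$ consist of some of the 2-clauses of $F$, and let $K'$ consist of the 2-clauses of $K$ whose chains lie entirely in $F'$. Then:*

*(a) $D(F')=D(K')$.*

*(b) A marked literal is in $S(F')$ if and only if it is a literal of $K$ lying in $S(K')$. The same holds with $B$ in place of $S$.*

*(c) Let $Y(K',\mathbf j)$ be the total length of the clauses of $K'$ with both literals in $S(K')$. Then $|Y(F')-Y(K',\mathbf j)|\le v$.*

*Proof.* Let $L$ be an autarky of $F$ covering $V\setminus U$. It contains every marked literal outside the core. No arc leaves $L$ or enters its negation. So $L$ is disjoint from $S(F')\supseteq B(F')$, no variable outside $U$ is contradictory, and paths between literals of the core stay in the core. Moreover, $L$ extends any assignment of $U$ without further violations. We may thus replace $F'$ by $F'[U]$.

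A chain with ends $\ell,\ell'$ contributes one path from $\bar\ell$ to $\ell'$ and one from $\bar\ell'$ to $\ell$. Both are broken if any of its clauses is missing. This proves (b) for $S$. It also shows that a link is contradictory exactly when its chain is complete and $\ell,\ell'\in S(K')$, which proves (c).

Finally, fix the values of the variables of $K$. The links of a chain can be set to satisfy all its clauses in $F'$, unless the chain is complete and $\ell,\ell'$ are both false. In that case the best setting violates exactly one clause. This proves (a), and (b) for $B$. ∎

*Proof of Theorem 1.1.* Fix $\lambda_1,\dots,\lambda_p\le\lambda_0$ and put $\Lambda_r=\gamma\lambda_r$. Define $a$ by (1.2) with $\lambda=\lambda_0$. Given nonnegative constants $\alpha_r,\alpha_r',\beta_r,\beta_r'$, let $h$ be the sum of the $2p$ selectors
$$h^r_i=n^{-2/3}(\alpha_r+\alpha_r'w_i),\qquad h^{p+r}_i=n^{-2/3}(\beta_r+\beta_r'w_i),\qquad 1\le r\le p .$$

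Give each 2-clause of $F(a,h)$ an independent uniform label in $[0,1]$. Keep those with label at most $(1+\lambda_rn^{-1/3})/(1+\lambda_0n^{-1/3})$. Then delete repeated copies and clauses on a single variable. The resulting formulas $F_r$ have the joint law of the $F_n(\lambda_r)$.

Let $\mathcal E$ be the event that, for each $r\le p$, no mark of colour $r$ is in $S(F_r)$ and no mark of colour $p+r$ is in $B(F_r)$. Let $f$ be a bounded continuous function, evaluated at $(D(F_r),n^{-1/3}Y(F_r))_{r\le p}$. Conditioning on the 2-clauses and their labels gives
$$\mathbb E\Big[f\cdot\exp\Big(-\sum_{r\le p}\big(h^r(S(F_r))+h^{p+r}(B(F_r))\big)\Big)\Big]=\mathbb E[f;\mathcal E]. \tag{2.4}$$

By Theorem 2.5, with high probability every chain of the core has length at least $2$. On this event the core has no repeated clause and no clause on a single variable. The chain $e$ then lies in $F_r$ exactly when all its $j_e+1$ labels are small enough. If $\eta^2j_e\to y_e$, the probability of this tends to $e^{-(\Lambda_0-\Lambda_r)y_e}$.

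Accordingly, sample a coloured pair $(K,\mathbf y)$ from $\mathbf P_{\Lambda_0,\theta}$. Take independent standard exponentials $E_e$, and let $K_r$ consist of the clauses with $\Lambda_0-E_e/y_e\le\Lambda_r$. By Theorem 2.5 and Lemma 2.6, the expression (2.4) converges to
$$\mathbf E\Big[f\big((D(K_r),\gamma Y(K_r,\mathbf y))_{r\le p}\big)\,;\ \mathcal E\text{ holds with }K_r\text{ in place of }F_r\Big]. \tag{2.5}$$

We next check tightness. Let $N$ be the number of marks in $S(F_r)$. Given $F_r$, it is Poisson with mean $h(S(F_r))$. By Lemma 2.6, $N\le k$, and $N\ge1$ implies $m\ge1$. Proposition 2.4 therefore gives
$$\mathbb E\,e^{h(S(F_r))}=\mathbb E\,2^N\le1+C. \tag{2.6}$$
As the constants in $h$ are arbitrary, all exponential moments of the first four coordinates are bounded. Also $D\le m$ and $Y\le j+2m+k$, and both vanish when $m=0$. So Proposition 2.4 bounds all moments of the last two coordinates.

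The vectors in the theorem are thus tight, and (2.5) determines every subsequential limit. They therefore converge, together with their moments. The limit (2.5) depends on the constants only through $\sigma(\alpha_r+\alpha_r')$ and $\sigma(\beta_r+\beta_r')$. Hence the limits of sizes and weights coincide, and after removing the factors $\sigma$ and $\gamma$ the law does not depend on $w$. ∎

*Proof of Corollary 1.3.* Take $h=0$ and $\lambda_0=\lambda_1=\lambda$ above. With high probability the core of $F(a,0)$ is contained in $F_1$, and it is then also the core of $F_1$. Now apply Theorem 2.5. ∎

**Remark 2.7.** For $w\equiv1$, the convergence in distribution also holds for the formulas with exactly $\lfloor n+\lambda n^{2/3}\rfloor$ clauses. Order the clauses by their exponentials. With high probability, the initial segment of this size lies between the two formulas $F_n(\lambda\pm n^{-1/12})$. If $\lambda_0>\lambda$, then with high probability these two formulas contain the same complete chains, and Lemma 2.6 applies as before.

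### 2.3. Properties of the limit

Let $N(K)$ be the number of marks of $K$ that lie in $S(K)$. By the preceding proof, its law under $\mathbf P_{\Lambda,\theta}$ is Poisson with random mean $\theta\Sigma(\Lambda)$. Thus
$$\mathbb E\big[\Sigma(\Lambda)^qe^{-\theta\Sigma(\Lambda)}\big]=q!\,\theta^{-q}\,\mathbf P_{\Lambda,\theta}(N(K)=q),\qquad q\ge1 .$$
The function $\Psi_\Lambda$ is non-increasing, being the limit of $\theta\mapsto\pi(a,\theta\eta a)$, and so it is continuous almost everywhere. Let $\theta\downarrow0$, using Lemma 2.1 for domination. Shapes with more than $q$ marks drop out, and we obtain
$$\mathbb E\,\Sigma(\Lambda)^q=q!\sum_{K\in\mathcal K_q}\nu(K)\int_0^\infty\frac{y^{m-1}}{(m-1)!}\,e^{\Lambda y}\,\Psi_\Lambda(2y)\,dy. \tag{2.7}$$
Here $\mathcal K_q$ consists of the shapes in $\mathcal K$ with exactly $q$ marks, all in the spine. By (2.6), these moments determine the law.

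**Lemma 2.8.** *Every $K\in\mathcal K_q$ has $m\ge2q$. Let $t_q$ be the sum of $\nu(K)$ over those with $m=2q$. Then $t_q\ge1/4$ and*
$$1+\sum_{q\ge1}t_q\theta^q=\exp\Big(\frac{1-\sqrt{1-2\theta}}2\Big).$$

*Proof.* View $K$ as a multigraph on its variables, with literal occurrences as signed half-edges. The marked variables are its leaves. A directed path projects to a walk that enters and leaves each intermediate vertex through half-edges of opposite signs. In particular, the walk does not backtrack.

Every component therefore contains a cycle: it is either 3-regular, or it has a mark $\ell\rightsquigarrow\bar\ell$. So $m\ge v$. Since $2m=3v-2q$, we get $m\ge2q$, with equality exactly when all components are unicyclic.

In a unicyclic component, each vertex $x$ of the cycle carries a pendant tree. The walk from a leaf of that tree back to itself must climb to $x$, go round the cycle and descend again. Hence the two cycle half-edges have equal signs at $x$ and opposite signs at every other cycle vertex. As this holds for every $x$, the cycle is a single clause $\ell\vee\ell$. At each inner vertex of the tree, the upper half-edge must be opposite in sign to both lower ones.

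Conversely, such a component has all its marks in the spine. It is lean, because each literal reaches either its own negation or the negation of a mark.

The shapes with $m=2q$ thus correspond to forests of unordered full binary trees, with one loop attached to each tree. Summing $\nu$ over the labellings and signs of one forest gives a factor $1/2$ per tree, divided by the number of automorphisms. The generating function is therefore $e^{T/2}$, where $T=\theta+T^2/2$. A single tree in which every inner vertex has a leaf child contributes at least $1/4$. ∎

*Proof of Theorem 1.2.* (a) The set reachable from the marks is inconsistent exactly when $\ell\rightsquigarrow\bar\ell'$ for some marks $\ell,\ell'$, possibly equal. No autarky can contain such a mark, so both lie in the core. This event therefore contains $\{N\ge1\}$ and is contained in $\{N\ge1\}\cup\{k\ge2\}$.

By Lemma 2.1, $\mathbf P_{\Lambda,\theta}(k\ge2)=O(\theta^2)$ as $\theta\downarrow0$. Proposition 2.2 then gives
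$$\mathbb E\Sigma(\Lambda)=\lim_{\theta\downarrow0}\theta^{-1}\,\mathbb E\big[1-e^{-A_\theta}\big].$$
By Girsanov's theorem and integration by parts, the law of $W$ stopped at $\tau=\tau_\theta$ has density
$$\exp\big(-\Lambda\theta+2A_\theta-\Lambda^2\tau/2+\Lambda\tau^2-2\tau^3/3\big)$$
with respect to that of stopped Brownian motion. Under the latter law, $\tau$ has density $\theta e^{-\theta^2/2t}/\sqrt{2\pi t^3}$. Given $\tau=t$, the path $\theta+W$ is a three-dimensional Bessel bridge from $\theta$ to $0$ [4].

Realise this bridge as the norm of a Brownian bridge in $\mathbb R^3$. Its area then differs from $t^{3/2}\mathcal A$ by at most $\theta t/2$. Also $\mathbb P(\mathcal A>x)=e^{-(6+o(1))x^2}$ as $x\to\infty$ [16], so $\mathbb Ee^{2t^{3/2}\mathcal A}=e^{(1/6+o(1))t^3}$. Using $e^{2A}-e^A\le Ae^{2A}$ near $t=0$, dominated convergence gives the formula.

(b) Put $\Lambda=-M$ and multiply (2.7) by $M^{2q}$. By Lemma 2.1(a),(b), the terms with $m>2q$ contribute at most
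$$CM^{2q}\int_0^\infty y^{2q}e^{-My/2}\,dy=O(1/M).$$
In the remaining terms substitute $y=x/M$. We have $\Psi_{-M}(2x/M)\to1$, because $A_{2x/M}\to0$ in probability and $\Phi\ge1-\mathcal V1$ tends to $1$ at $-\infty$. Hence $M^{2q}\,\mathbb E\Sigma(-M)^q\to q!\,t_q$. By Lemma 2.8 these are the moments of the stated hitting time, and they determine its law.

(c) The spine grows when clauses are added, so $\mathbb P(\Sigma(\Lambda)=0)$ is non-increasing in $\Lambda$. By (b) it tends to $0$ at $-\infty$. It therefore vanishes everywhere.

For a suitable $C$, the event $\{|W(t)+t^2|\le C+t^2/2\text{ for all }t\}$ has probability at least $1/2$. On it, for large $\theta$, the time $\tau_\theta$ is of order $\sqrt\theta$, so $A_\theta=O(\theta^{3/2})$ and $\Phi(\Lambda-2\tau_\theta)\ge1/2$. Thus $\Psi_\Lambda(\theta)\ge ce^{-C\theta^{3/2}}$ for large $\theta$.

Fix $M>0$. In (2.7), keep only the terms with $m=2q$ and the range $M\sqrt q\le y\le M\sqrt q+1$. This gives $\liminf_q(\mathbb E\Sigma(\Lambda)^q)^{1/q}\ge M^2/2$. Since $M$ is arbitrary, the support is unbounded. ∎

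## 3. Studying the roots

Let $a$ be $\Lambda$-critical. Using the clocks of all variables, including the roots, put
$$X(t)=-t+\sum_{i\in V}a_i\mathbf 1_{\{J_i\le t\}},\qquad X_2(t)=2\sum_{i\in V}a_i^2\mathbf 1_{\{J_i\le t\}} .$$
The next lemma is proved in the appendix.

**Lemma 3.1.** *Uniformly on compact sets, $\eta^{-1}X(t/\eta)\to W(t)$ in distribution and $\eta^{-2}X_2(t/\eta)\to2t$ in probability.*

Following [1, Section 3], we show that the selector matters only through the total weight of the roots.

*Proof of Proposition 2.2.* Let $\mathcal R$ be the set of marked literals. It is consistent with probability at least $1-\sum h_i^2$. Its weight $a(\mathcal R)$ has mean $(\theta+o(1))\eta$ and variance at most $2\sum h_ia_i^2=o(\eta^2)$. Hence $a(\mathcal R)/\eta\to\theta$ in probability, and
$$\sum_{\ell\in\mathcal R}a_\ell^2\le a_*\,a(\mathcal R)=o_{\mathbb P}(\eta^2). \tag{3.1}$$

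Up to time $t/\eta$, the processes $Q$ and $a(\mathcal R)+X$ differ by at most the weight of the roots whose own clocks have rung. Given $\mathcal R$, this weight has mean at most $2t\eta^{-1}\sum_{\mathcal R}a_\ell^2=o_{\mathbb P}(\eta)$. Thus $\eta^{-1}Q(\cdot/\eta)\to\theta+W$ in distribution. Almost surely $\tau_\theta$ is finite and $W$ goes below $-\theta$ immediately after it. Therefore
$$\Big(\eta\tau,\int_0^\tau Q\Big)\to(\tau_\theta,A_\theta)\quad\text{in distribution}.$$
This proves the second assertion.

By (3.1) and Lemma 3.1, passing from $V$ to $I$ reduces $2\sum a_i^2$ by $(2\eta\tau+o_{\mathbb P}(1))\eta^2$. It reduces $2\sum a_i^3$ by at most $a_*$ times as much, which is $o_{\mathbb P}(\eta^3)$. So $\operatorname{dist}(a|_I,\Lambda-2\eta\tau)\to0$ in probability.

Couple the pairs displayed above so that they converge almost surely. For each $\varepsilon>0$, with high probability $\pi(a|_I)$ then lies between the values $\Phi^\pm_\varepsilon(\Lambda-2\tau_\theta)$. Insert this in (1.3), and let $n\to\infty$ and then $\varepsilon\downarrow0$. ∎

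*Proof of Proposition 2.3.* Suppose that the variable $x$ of $K$ has $d(x)$ occurrences in 2-clauses and $k(x)$ marks. By (2.1) and (P2),
$$P_n(K,\mathbf j)=\frac{\omega(K)}{v!}\sum\ \prod_{x=1}^va_{i_x}^{d(x)}h_{i_x}^{k(x)}\prod_{x=v+1}^{v+j}2a_{i_x}^2\cdot e^{-b^2/2-2\sum_Uh_i}\,\pi(a|_{V\setminus U},h+ba). \tag{3.2}$$
The sum is over distinct indices $i_1,\dots,i_{v+j}$, which form the set $U$.

Since $K$ is lean and has no links, each type $(d(x),k(x))$ has sum at least $2$ and differs from $(2,0)$. For the cubic types we have
$$\sum_ia_i^3=\eta^3/2,\qquad\sum_ia_ih_i=(\theta+o(1))\,\eta/2 .$$
For every other type, $\sum_ia_i^{d(x)}h_i^{k(x)}=o(\eta^{d(x)})$. If $k(x)\le1$ this follows from $a_*=o(\eta)$, and if $k(x)\ge2$ we also use $\sum h_i^2\to0$. Moreover $\sum_xd(x)=2m$ and $(2\sum a_i^2)^j=e^{\Lambda\eta^2j+o(1)}$. Bounding the last two factors of (3.2) by $1$ proves the first assertion.

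Now let $K$ be cubic and coloured. In the first product of (3.2), $h$ is replaced by $h^r$ at a mark of colour $r$. If some colour in use has $\theta_r=0$, the preceding bound already gives the limit $0$. Otherwise, sample the indices independently, with probabilities proportional to $a_i^3$, $a_ih_i^r$ or $a_i^2$ according to their role. Then (3.2) equals
$$(1+o(1))\,\eta^{2m}\nu(K)\prod_r\theta_r^{k_r}\,e^{\Lambda y}\;\mathbb E\Big[\mathbf 1_{\{\text{distinct}\}}\,e^{-b^2/2-2\sum_Uh_i}\,\pi(a|_{V\setminus U},h+ba)\Big].$$

The probability that two indices coincide is at most
$$Cj^2\sum_ia_i^4+Cja_*^2+o(1)=o(1).$$
The weight of a sampled link has mean $(1+o(1))\eta^3$, and the total weight of the links has variance $O(j\sum a_i^4)=o(\eta^2)$. Hence $b/\eta\to2y$ in probability. The mean of $\sum_Uh_i$ is at most $Cj\sum a_i^2h_i+v\max_ih_i=o(1)$.

It follows that $\sum_Ua_i^2\le a_*b=o_{\mathbb P}(\eta^2)$, that $\sum_Ua_i^3=o_{\mathbb P}(\eta^3)$, and that $\sum_Ua_ih_i=o_{\mathbb P}(\eta)$. Every subsequence thus has a further subsequence along which, almost surely, $a|_{V\setminus U}$ is $\Lambda$-critical and $h+ba$ is a root selector of intensity $\theta+2y$. Proposition 2.2 and Fatou's lemma complete the proof. ∎

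## 4. Proof of Proposition 2.4

A large core creates many roots, and we first show that they are unlikely to propagate without conflict. We will twice use the inequality
$$\sum_i(a_is)^2\min(a_is,1)\ge\tfrac12(\eta s)^2\min(\eta s,\eta/a_*),\qquad s\ge0, \tag{4.1}$$
which follows from $\min(a_is,1)\ge a_i\min(s,1/a_*)$. Put
$$g(x)=2e^{-x}-e^{-2x},\qquad Z_I(s)=e^{s^2/2}\prod_{i\in I}g(a_is).$$

**Lemma 4.1.** *For all $I\subseteq V$ and $b,s\ge0$,*
$$e^{-b^2/2}\,\pi(a|_I,ba)\le Ce^{-sb}Z_I(s).$$

*Proof.* We have $(\log g)'(x)\ge-2(1-e^{-x})$, and so $\log g(x)\ge-x^2+cx^2\min(x,1)$. By (4.1),
$$\log Z_V(s)\ge-C(\eta s)^2+c(\eta s)^2\min(\eta s,\eta/a_*).$$
Since $\eta/a_*\to\infty$, the right side is bounded below. As $g\le1$, it follows that $Z_I(s)\ge c$ for all $I$ and $s$. This settles the case $b=0$.

For $b>0$, adjoin to $I$ a new variable of weight $b$, and take one of its literals as the only root. The left side of (1.3) is then $e^{-b^2/2}\pi(a|_I,ba)$. It is therefore at most $\mathbb Ee^{-\int_0^\tau Q}$, with $Q(0)=b$.

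Let $I_t=\{i\in I:J_i>t\}$, and for $t\le s$ define
$$M_t=\exp\Big(-\int_0^tQ-(s-t)Q(t)\Big)Z_{I_t}(s-t).$$
Write $u_i=a_i(s-t)$. Between jumps, $\log M_t$ has derivative $-\sum_{I_t}a_ig'(u_i)/g(u_i)$. When the clock of $i$ rings, which happens at rate $2a_i$, the process is multiplied by $e^{-u_i}/g(u_i)$. Since $g'(x)=2e^{-x}-2g(x)$, these effects cancel, and $M$ is a bounded martingale.

Finally, $M_{\tau\wedge s}\ge c\,e^{-\int_0^\tau Q}$ and $M_0=e^{-sb}Z_I(s)$. Optional stopping gives the claim. ∎

*Proof of Proposition 2.4.* We sum (2.1) over all possible cores.

*Step 1: factorisation.* Fix a set of $j$ links, the set of other variables of the core, and the numbers $d_\ell,k_\ell$ for the latter, with $\sum d_\ell=2m\ge2$. By (P1) and (P2), the sum of $\omega(H)\prod_\ell d_\ell!\,k_\ell!$ over the corresponding cores is at most
$$(2m-1)!!\;2^j\,\frac{(m+j-1)!}{(m-1)!}\le m\,2^{m+j}(m+j-1)!=2m\int_0^\infty R^{2m+2j}e^{-R^2/2}\,\frac{dR}R .$$
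Put $\rho=\eta R$ and $R'=(1+\varepsilon)\max(R,1/\eta)$. Since $m\ge1$,
$$m(1+\varepsilon)^mR^{2m}\le C\min(\rho,1)^2R'^{\,2m}.$$

In (2.1), removing the marks outside $U$ can only increase $\pi$. We then apply Lemma 4.1 under the integral, with a value $s=s(R)$ to be chosen. Each variable is outside the core, is a link, or is another core variable, and in the last case both its literals occur. Summing over these choices bounds the expectation in the proposition by
$$C\int_0^\infty\min(\rho,1)^2\,e^{(s^2-R^2)/2}\prod_iG_i\;\frac{d\rho}\rho, \tag{4.2}$$
where
$$G_i=g(a_is)+e^{-2a_is}\Big[(1+\eta^2)a_i^2R^2+\big(e^{a_iR'+2h_i}-1\big)^2-a_i^2R'^{\,2}\Big].$$

*Step 2: the range $\rho\le1$.* Take $s=0$. Both $a_iR'$ and $h_i$ are uniformly small, so
$$G_i\le1+(1+\eta^2)a_i^2R^2+C\big(a_i^3/\eta^3+h_ia_i/\eta+h_i^2\big).$$
Hence $\prod_iG_i\le Ce^{R^2/2}$, and this range contributes $O(1)$ to (4.2).

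*Step 3: the range $\rho>1$.* Take $s=3R/4$ and put $u_i=a_iR/4$. If we drop $h_i$ and the term $\eta^2a_i^2R^2$, then $G_i$ becomes $G^\varepsilon(u_i)$, where
$$G^\varepsilon(u)=g(3u)+e^{-6u}\big[16u^2+\varphi(4(1+\varepsilon)u)\big],\qquad\varphi(x)=(e^x-1)^2-x^2 .$$
For $\varepsilon=0$ this simplifies to
$$G^0(u)=e^{2u}-2e^{-2u}+2e^{-3u}=1+7u^2-5u^3+O(u^4).$$
The fourth derivative of $G^0$ is at most $16e^2+162<288$ on $[0,1]$. On that interval, therefore,
$$G^0(u)\le1+7u^2-5u^3+12u^4\le e^{7u^2}-5u^3 .$$
Also $G^\varepsilon(u)-G^0(u)=O(\varepsilon u^3)$ there. Fix $\varepsilon\in(0,1/8]$ so small that $G^\varepsilon(u)\le e^{7u^2}-4u^3$ on $[0,1]$. For $u\ge1$ we have $G^\varepsilon(u)\le1+e^{3u}\le e^{4u^2}$. Thus, for some $c_0\in(0,3]$ and all $u\ge0$,
$$G^\varepsilon(u)\le\overline G(u):=\exp\big(7u^2-c_0u^2\min(u,1)\big).$$

The dropped terms total at most $16\eta^2u_i^2+Ce^{3u_i}(h_iu_i+h_i^2)$. Since $\overline G(u)\ge e^{4u^2}\ge\max(1,e^{3u-1})$, we obtain
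$$G_i\le\overline G(u_i)\exp\big(C(\eta^2u_i^2+h_iu_i+h_i^2)\big).$$

Now $(s^2-R^2)/2=-7R^2/32$, while $7\sum u_i^2=7R^2/32+O(\rho^2)$ and $\sum h_iu_i=O(\rho)$. By (4.1),
$$e^{(s^2-R^2)/2}\prod_iG_i\le\exp\big(C\rho^2-c\rho^2\min(\rho,\eta/a_*)\big).$$
As $\eta/a_*\to\infty$, the right side is at most a constant times $e^{-\rho^2}$. So this range also contributes $O(1)$ to (4.2). ∎

## Appendix A. Technical results

*Proof of Lemma 3.1.* The argument is standard; compare [1, 3]. Since $a_*=o(\eta)$, the variable $\eta^{-2}X_2(t/\eta)$ has mean $2t+o(1)$ and variance at most $8t\eta^{-5}\sum a_i^5=o(1)$. Monotonicity in $t$ makes the convergence uniform on compact sets.

The compensator of $\eta^{-1}X(t/\eta)$ is
$$\int_0^t\eta^{-2}\Big(2\sum_ia_i^2-1-X_2(u/\eta)\Big)du,$$
which converges to $\Lambda t-t^2$, uniformly on compact sets in probability. The martingale part has jumps at most $a_*/\eta\to0$. Its predictable quadratic variation is
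$$\int_0^t2\eta^{-3}\sum_ia_i^3\mathbf 1_{\{J_i>u/\eta\}}\,du=t+O\big(t\,a_*\eta^{-3}X_2(t/\eta)\big)=t+o_{\mathbb P}(1).$$
Martingales whose jumps vanish uniformly and whose continuous predictable variations tend to $t$ converge to Brownian motion [12, Theorem 7.1.4]. ∎

*Proof of Lemma 2.1.* (a) Consider cubic shapes with $k$ marked and $u$ unmarked variables, so that $2m=3u+k$. There are $\binom vk$ choices of the marked labels and $2^v$ sign patterns. By (P1), the sum of $\nu(K)$ over these shapes is at most $(2m-1)!!/(2^uu!\,k!)$.

Since $(2m-1)!!/(m-1)!\le m2^m$, the left side of (a) is at most
$$\sum_{u,k\ge0}\frac my\cdot\frac{(2y)^m\theta^k}{2^uu!\,k!},\qquad m=\frac{3u+k}2 .$$
This sum equals the right side.

(b) Let $Q=\theta+W$, fix $s\ge0$, and write $r=s-t$. By Itô's formula,
$$\exp\Big(-\int_0^tQ-rQ(t)+\frac{r^3}2-\frac{(\Lambda-2t)r^2}2\Big),$$
stopped at $\tau_\theta\wedge s$, is a bounded martingale. Since $r^3/2-\Lambda r^2/2\ge-2\Lambda_+^3/27$ for $r\ge0$, its final value is at least $\exp(-A_\theta-2\Lambda_+^3/27)$. Therefore
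$$T_\theta1(\Lambda)\le\exp\big(-s\theta+s^3/2-\Lambda s^2/2+2\Lambda_+^3/27\big).$$
Take $\theta=2y$ and $s=\sqrt y$.

(c) The first claim follows from (a), (b) and dominated convergence. Choose $\Lambda_0$ with $\mathcal V1\le1/2$ on $(-\infty,\Lambda_0]$. The value $\mathcal Vf(\Lambda)$ involves $f$ only on $(-\infty,\Lambda]$. So the supremum of $f$ on $(-\infty,\Lambda_0]$ is at most half of itself, and $f$ vanishes there.

Suppose that $\Lambda_1=\inf\{\Lambda:f(\Lambda)>0\}$ is finite. For $\delta\in(0,1]$, let $f_\delta$ be the supremum of $f$ on $[\Lambda_1,\Lambda_1+\delta]$. The hitting times $\tau_\theta$ increase with $\Lambda$. Hence, for $\Lambda$ in this interval,
$$T_{2y}f(\Lambda)\le f_\delta\,\min\big\{T_{2y}1(\Lambda),\ \mathbb P_{\Lambda_1}(2\tau_{2y}\le\delta)\big\},$$
where $\mathbb P_{\Lambda_1}$ refers to the drift parameter $\Lambda_1$. For each $y>0$ the probability tends to $0$ as $\delta\downarrow0$. By (a), (b) and dominated convergence, $f_\delta\le f_\delta/2$ for small $\delta$. Thus $f_\delta=0$, contradicting the definition of $\Lambda_1$. ∎
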